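# Large gaps of the Sine$_\beta$ process on several intervals and reconstruction by the topological recursion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine to all orders the asymptotic expansion of the probability that the Sine$_\beta$ process has no point in a dilated union of $m$ intervals, for every $m$ and every $\beta>0$. The leading term contains a theta function of a hyperelliptic curve of genus $m-1$, and we compute its multiplicative constant. For $\beta=2$ this completes the formula of Deift, Its and Zhou, whose constant was known for at most two intervals. We also prove that the conditioned process has a topological type expansion, so that its correlation functions are reconstructed by the $\beta$-deformed topological recursion.

*MSC codes:* 60B20, 34M56, 41A60, 14H42.

## 1. Introduction

The probability that an interval in the bulk contains no eigenvalue of a large Hermitian random matrix is a $\tau$-function of the fifth Painlevé equation. For a union of intervals it is the $\tau$-function of an isomonodromic system whose times are the endpoints [JMMS]. For one interval, its large gap expansion was predicted by Dyson [Dy], and the constant factor was established in [Kr, Eh, DIKZ].

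On the algebraic side, Iwaki, Marchal and Saenz [IMS], extending [MEB], proved the topological type property for the Lax pairs of the six Painlevé equations. The corresponding $\tau$-functions are therefore computed by the topological recursion [EO]. Their spectral curves have genus zero and their results are formal. They ask how general $\tau$-functions arise from the recursion, and point to Fourier series of partition functions. Iwaki [Iw] constructed such a series for Painlevé I. The recursion also exists for any Dyson index $\beta$ [CE], and it has been used to predict gap asymptotics when no determinantal formula is available [BEMN].

These questions meet in the problem of $m$ large gaps, where the curve has genus $m-1$. For $\beta=2$, Widom [Wi] found the leading exponential. Deift, Its and Zhou [DIZ] found the theta function oscillations, but left the constant undetermined. Fahs and Krasovsky [FK] computed it for $m=2$. To our knowledge the constant was unknown for $m\ge3$, and no formula of this precision was known for several gaps and general $\beta$. Our results hold for all $m$ and all $\beta>0$:

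- We expand the gap probability to all orders, as a sum over the numbers of points trapped between the gaps. Every non-decaying term is explicit, including the constant (Theorem 4.1).
- Given these numbers, the correlation functions have a topological type expansion and obey the topological recursion (Theorem 4.2).

The subject of the paper is $m\ge2$. The case $m=1$, studied in [VV, Fo], is included and serves as a check.

Theta functions arise in the same way in multi-cut matrix models [BDE, Sh1, BG, CFWW]. Those results concern macroscopic gaps and do not apply here, since the number of particles tends to infinity before the gaps grow. The main step of our proof is a concentration estimate that is uniform in the number of particles. It combines the moment form of the loop equations, as in [BMP], with the resampling of one particle, as in [Am]. The use of transport maps and of decoupled bands follows [Sh2, BG].

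Section 2 defines the gap probabilities, and Section 3 the spectral curve and the recursion. The theorems are stated in Section 4 and discussed in Section 5. They are proved in Appendices A–E.

## 2. Gap probabilities and $\tau$-functions

Fix $\beta>0$ and put
$$\kappa=\beta/2,\qquad q=1-1/\kappa,\qquad w=\kappa q^2=\kappa+\kappa^{-1}-2 .$$
Let $\theta_1,\dots,\theta_N\in(-\pi,\pi]$ have density proportional to $\prod_{i<j}|e^{i\theta_i}-e^{i\theta_j}|^\beta$. The point process $\{N\theta_i/2\}$ converges in law to a stationary process of intensity $1/\pi$ [KS]. This is the Sine$_\beta$ process.

Let $a_1<b_1<\dots<a_m<b_m$. The *gaps* are $J_j=(a_j,b_j)$, with union $J$. The *bands* are $I_j=[b_j,a_{j+1}]$ for $1\le j<m$, and $I_0=(\mathbb R\cup\{\infty\})\setminus(a_1,b_m)$. Their union is $I$.

**Definition 2.1.** $E(s)$ is the probability that Sine$_\beta$ has no point in $sJ$. For $\mathbf N=(N_1,\dots,N_{m-1})$, $E(s;\mathbf N)$ is the probability that, in addition, it has exactly $N_j$ points in $sI_j$ for each $j\ge1$.

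For $\beta=2$, $E(s)$ is the Fredholm determinant on $L^2(J)$ of the kernel $\frac{\sin s(x-x')}{\pi(x-x')}$, that is, the $\tau$-function of [JMMS].

We approximate the process as follows. Put
$$N'=N-q,\qquad L=N'/s,\qquad x_0=(a_1+b_m)/2,\qquad p=x_0+iL .$$
The points $\lambda_i=x_0+L\tan(\theta_i/2)$ have density proportional to
$$\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_i|\lambda_i-p|^{-\beta N'}.\tag{2.1}$$
Let $E_N(s;\mathbf N)$ be the probability that $J$ is empty and that $I_j$ contains $N_j$ of these points for $j\ge1$. By the convergence above and stationarity, $E_N(s;\mathbf N)\to E(s;\mathbf N)$. The same holds for the probability that $J$ is empty.

Finally, let $H(n)=\prod_{j=0}^{n-1}\Gamma(1+j\kappa)$. We define $\chi$ as the constant term in the expansion
$$\log H(n)=\Big(\tfrac\kappa2n^2+\tfrac{1-\kappa}2n+\tfrac{w-1}{12}\Big)\log n+\kappa\Big(\tfrac{\log\kappa}2-\tfrac34\Big)n^2+\tfrac{(1-\kappa)(\log\kappa-1)+\log2\pi}2\,n+\chi+O(1/n),\tag{2.2}$$
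which follows from Stirling's formula. For $\beta=2$ we have $\chi=\zeta'(-1)$.

## 3. Spectral curve and topological recursion

### 3.1 The spectral curve

The letter $e$ runs over the $2m$ endpoints. Put $R(x)=\prod_e(x-e)$ and $\Delta=\prod_{e<e'}|e-e'|$. Let $P$ be the monic polynomial of degree $m$ with $\int_{J_j}P/\sqrt{|R|}\,dx=0$ for all $j$. It has one zero $c_j$ in each gap.

**Definition 3.1.** The spectral curve is $y^2=-P(x)^2/R(x)$. Its physical sheet is $D=\mathbb C\setminus I$, with $y\to-i$ as $x\to+i\infty$.

As in [IMS], the right-hand side has double zeros. We use the following geometric quantities.

- The function $\Phi(x)=|\operatorname{Im}\int_{b_m}^xP/\sqrt R|$ is harmonic in $D$ and vanishes on the bands. Set
$$\alpha_2=\frac1\pi\int_J\Phi\,dx,\qquad \alpha_1=\sum_{j=1}^m\Phi(c_j),\qquad \Omega_j=\frac1\pi\int_{I_j}\frac{|P|\,dx}{\sqrt{|R|}}\quad(1\le j<m).$$
- $A$ is the matrix $A_{jl}=\frac1\pi\int_{I_j}x^{l-1}dx/\sqrt{|R|}$, $1\le j,l<m$. An empty determinant is $1$.
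- $\mathsf g(x,x')$ is the Green function of $D$, and $\tilde{\mathsf g}(x,x')=\mathsf g(x,x')+\log|x-x'|$ is its regular part.
- $\omega_x$ is the harmonic measure of $D$ seen from $x$, and
$$\bar k_j=\frac q2\Big(1-\sum_{l=1}^m\omega_{c_l}(I_j)\Big)\qquad(1\le j<m).$$
- For $k\in\mathbb R^{m-1}$, $\sigma_k$ is the signed measure on $I$ with total mass $0$, with mass $k_j$ on $I_j$, and with logarithmic potential constant on each band. Its energy $Q(k)=-\iint\log|x-x'|\,d\sigma_kd\sigma_k$ is a positive definite quadratic form. The matrix $iQ/\pi$ is a period matrix of the curve.

### 3.2 Topological recursion

Let $B(z,z')dz\,dz'$ be the Bergman kernel of the curve with zero periods around the bands. Let $z\mapsto z^\dagger$ exchange the sheets. For $k\in\mathbb R^{m-1}$ the initial data on $D$ are
$$W_1^{(0)}=y,\qquad W_2^{(0)}=\frac1\kappa\Big(B(z,z')-\frac1{(z-z')^2}\Big),$$
$$W_1^{(1/2)}(z)=\int\frac{1}{z-x}\,d\Big(\frac q4\sum_e\delta_e-\frac q2\sum_j\omega_{c_j}+\sigma_{k-\bar k}\Big)(x).$$
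The recursion kernel is $\mathcal K(z_0,z)=\frac{1}{2y(z)}\int_z^{z^\dagger}B(\cdot,z_0)$, integrated along a path close to the band near which $z$ lies. It is holomorphic in $z$ near $I$, including at $\infty$.

**Definition 3.2** (cf. [CE, BEMN]). For $g\in\frac12\mathbb Z_{\ge0}$, $2g-1+n>0$ and $Z=\{z_1,\dots,z_n\}$,
$$\begin{aligned}W^{(g)}_{n+1}(z_0,Z)=\oint_\Gamma\frac{dz}{2\pi i}\,\mathcal K(z_0,z)\Big[&W^{(g-1)}_{n+2}(z,z,Z)+{\sum}'\,W^{(g_1)}_{1+|Z_1|}(z,Z_1)W^{(g_2)}_{1+|Z_2|}(z,Z_2)\\&+q\,\partial_zW^{(g-1/2)}_{n+1}(z,Z)+\frac1\kappa\sum_{a=1}^n\frac{W_n^{(g)}(z,Z\setminus z_a)}{(z-z_a)^2}\Big].\end{aligned}\tag{3.1}$$
The primed sum is over $g_1+g_2=g$ and $Z_1\sqcup Z_2=Z$, omitting terms that contain $W_1^{(0)}$. The contour $\Gamma$ is the positively oriented boundary of a thin neighbourhood of $I$ in the Riemann sphere.

## 4. Main theorems

We write $\langle k\rangle=1+|k|$, and define
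$$\mathcal C_\beta(J)=\Big(2^{\frac{1-7w}{12}}e^{3\chi}\Big)^m\,\frac{\kappa^{(m-1)/2}\,\prod_e|P(e)|^{(3w-1)/8}}{|\det A|^{1/2}\,\Delta^{w/4}}\,\exp\Big(-\frac w4\sum_{j,l=1}^m\tilde{\mathsf g}(c_j,c_l)\Big),$$
$$\mathcal A(s)=\mathcal C_\beta(J)\,s^{m(w-1)/4}\,e^{-\kappa\alpha_2s^2+(\kappa-1)\alpha_1s},\qquad \Theta(x)=\sum_{\mathbf N\in\mathbb Z^{m-1}}e^{-\kappa Q(\mathbf N-x)} .$$
The function $\Theta$ is positive and periodic. By Poisson summation it is a constant multiple of a Riemann theta function.

**Theorem 4.1.** Fix $\beta>0$ and $J$. The following hold as $s\to\infty$, for every $l_0\ge1$.

(i) There are $\eta>0$ and polynomials $F_l$ of degree at most $l+2$ such that, uniformly for $k=\mathbf N-s\Omega$ with $|k|\le\eta s$,
$$\log E(s;\mathbf N)=\log\mathcal A(s)-\kappa Q(k-\bar k)+\sum_{l=1}^{l_0-1}\frac{F_l(k)}{s^l}+O\Big(\frac{\langle k\rangle^{l_0+2}}{s^{l_0}}\Big).$$

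(ii) There are differential operators $\mathsf D_l$ with constant coefficients, of order at most $3l$, such that
$$E(s)=\mathcal A(s)\Big[\Big(\Theta+\sum_{l=1}^{l_0-1}s^{-l}\,\mathsf D_l\Theta\Big)(s\Omega+\bar k)+O(s^{-l_0})\Big].$$

No arithmetic condition on $\Omega$ is required. In particular, given the gaps, the numbers of trapped points are asymptotically a discrete Gaussian vector. For $\beta=2$ we have $q=w=0$, and the formula of [DIZ] is completed as
$$\begin{aligned}\log E(s)={}&-\alpha_2s^2-\frac m4\log s+\log\Theta(s\Omega)+m\Big(\frac{\log2}{12}+3\zeta'(-1)\Big)\\&-\frac18\sum_e\log|P(e)|-\frac12\log|\det A|+O(1/s).\end{aligned}$$
For $m=2$, Poisson summation and Thomae's formula turn this into the result of [FK]. For $J=(-1,1)$ and any $\beta$ we get $\mathcal C_\beta=2^{(1-13w)/12}e^{3\chi}$. This is the value predicted in [Fo], and it equals the known value $2^{7/24}e^{3\zeta'(-1)/2}$ at $\beta=1$.

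Now condition (2.1) on the event defining $E_N(s;\mathbf N)$. The *correlation functions* are the joint cumulants of the variables $\sum_i(z_a-\lambda_i)^{-1}$, $z_a\in D$.

**Theorem 4.2.** Let $k=\mathbf N-s\Omega$ stay bounded and let $\hbar=1/s$ be small. The correlation functions are locally bounded uniformly in $N$. Let $(W_n)_{n\ge1}$ be their limit along any subsequence $N\to\infty$.

(i) As $\hbar\to0$, locally uniformly on $D^n$,
$$W_n\sim\sum_{g\in\frac12\mathbb Z_{\ge0}}\hbar^{2g-2+n}\,W_n^{(g)},$$
where the coefficients are those of Section 3.2.

(ii) Along the same subsequence, with $p$ held fixed in the derivative,
$$\partial_e\log E_N(s;\mathbf N)\longrightarrow\kappa\operatorname*{Res}_{z=e}\big(W_2(z,z)+W_1(z)^2+qW_1'(z)\big).$$
The function in parentheses is rational, and the expansion (i) may be inserted in the residue term by term.

## 5. Conclusion

The gap probability on several intervals is a series over filling numbers, of the kind anticipated in [IMS]. Its terms are governed by the topological recursion for every $\beta$, although no Lax pair is used. Several questions remain.

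- We obtain the $F_l$ by integrating recursively computed coefficients along an explicit path. We give no closed formula for them, and we do not study the summability of the series.
- The set $J$ is fixed. Transitions in which gaps merge or close are not covered.
- The Airy$_\beta$ process is not covered. Step 4 in the proof of Proposition A.2 uses that $\infty$ is an interior point of a band.

## Appendix A. Proof of the concentration property

### A.1 Regular families of log-gases

Let $S=S_0\sqcup\dots\sqcup S_{m-1}$ consist of $m$ copies of $[-1,1]$, each with the measure $\varpi=du/(\pi\sqrt{1-u^2})$. Let $T_{j,l}$ be the $l$-th Chebyshev polynomial on $S_j$, extended by zero. Let $\mathcal O_\epsilon\supset S$ consist of $m$ copies of the ellipse $\{\cos\theta:|\operatorname{Im}\theta|<\epsilon\}$.

For a distribution $\xi$ on $S$ put $\|\xi\|_\epsilon=\sup_{j,l}e^{-\epsilon l}|\xi(T_{j,l})|$. For holomorphic $F$ and $\epsilon'>\epsilon$,
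$$\|\xi\|_{2\epsilon}^2\le\|\xi\|_\epsilon\|\xi\|_{3\epsilon},\qquad|\xi^{\otimes n}(F)|\le C\|\xi\|_\epsilon^n\sup_{\mathcal O_{\epsilon'}^n}|F|.\tag{A.1}$$

We divide $S$ into *blocks* in one of two ways. In the *fixed case* each $S_j$ is a block. In the *free case* $S$ is the only block.

A *datum* consists of $d\in[0,1]$, real analytic functions $r,f$ on $S$, and a symmetric real analytic function $K$ on $S\times S$. Let $\mathbf 1(u,u')$ indicate that $u$ and $u'$ lie on the same segment, and put
$$\Pi=\begin{cases}d^2+(1-d^2)u^2&\text{on }S_0,\\1&\text{elsewhere,}\end{cases}\qquad\varrho=1+\Pi r,\qquad\mathsf L(u,u')=\mathbf 1(u,u')\log|u-u'|+K(u,u').$$
A family of data is *regular* if:

1. $r,f,K$ extend to bounded holomorphic functions on a common $\mathcal O_{\epsilon_0}$, and the family is compact for uniform convergence there;
2. $\varrho>0$ on $S$;
3. $\mathsf L(\sigma,\sigma)<0$ for each nonzero signed measure $\sigma$ of finite energy which has mass zero on every block.

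Below, $\epsilon$ is so small that $4\epsilon<\epsilon_0$ and no $\varrho$ vanishes in $\mathcal O_{4\epsilon}$.

For $d>0$ and $M\ge1$, the *background* is $\mu=M\varrho\,\Pi^{-1}\varpi$. Put a prescribed number of particles $u_i$ in each block, and let $\nu=\sum_i\delta_{u_i}$ and $\xi=\nu-\mu$. The particles have density
$$\Psi\propto\exp\kappa\big[\mathsf L^{\ne}(\xi,\xi)+\xi(f)\big],$$
where $\ne$ means that the terms $\log|u_i-u_i|$ are omitted. The masses of $\xi$ on the blocks are deterministic and form a vector $k$.

The mass of $\mu$ on $S_0$ is of order $M/d$, so the number of particles is unbounded as $d\to0$ at fixed $M$. All constants below are uniform over a regular family and independent of $M$ and $k$.

### A.2 Loop equations

Let $\Lambda^2=M^2+\sum_j\sum_{l\le2}\xi(T_{j,l})^2$. We have $\mu(\Pi)\le CM$ and $u^2\le\Pi$. Taylor's formula at $u=0$ therefore gives
$$\nu(\Pi)\le C\Lambda,\qquad|\xi(\varphi)|\le C\Lambda\|\varphi\|_{C^2}.\tag{A.2}$$
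In particular $\Lambda$ is comparable to $M+\|\xi\|_\epsilon$.

Consider a vector field $v=(1-u^2)\Pi\psi$, with $\psi$ real on $S$ and bounded holomorphic on $\mathcal O_\epsilon$. Put $D_v=\sum_iv(u_i)\partial_{u_i}$ and $\mathcal L_v=(\kappa\Psi)^{-1}\sum_i\partial_{u_i}(v(u_i)\Psi)$. The density $\Psi$ is absolutely continuous in each variable and $v(\pm1)=0$. Hence, for smooth $F$,
$$\kappa\,\mathbb E[F\mathcal L_v]=-\mathbb E[D_vF].\tag{A.3}$$
Substituting $\nu=\mu+\xi$ and writing $\dot\mu=-(v\mu)'$, we find
$$\mathcal L_v=2\mathsf L(\xi,\dot\mu)+\mu(vf'-qv')+\mathcal Q_v,\tag{A.4}$$
$$\mathcal Q_v=\iint\Big[\mathbf 1(u,u')\frac{v(u)-v(u')}{u-u'}+2v(u)\partial_1K(u,u')\Big]d\xi\,d\xi+\xi(vf'-qv').$$

**Lemma A.1.** The variable $X_v=\mathcal L_v/\Lambda$ satisfies $(\mathbb EX_v^{2l})^{1/2l}\le C\sqrt l\,\sup|\psi|$ for all $l\ge1$.

*Proof.* Assume $\sup|\psi|=1$. The factor $\Pi$ cancels in $v\mu$, so $\dot\mu/M$ is $\varpi$ times a bounded holomorphic function. Its potential is again holomorphic, because $\int\log|u-u'|\,T_l(u')d\varpi(u')=-T_l(u)/l$ for $l\ge1$.

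On $S_0$ the function $\Pi'/\Pi$ is odd and $0\le u\Pi'/\Pi\le2$. Hence $\mu(v')/M$ is bounded, and it extends continuously to $d=0$.

Finally, $D_v\xi(\varphi)=\nu(v\varphi')=O(\Lambda\|\varphi'\|_\infty)$. With (A.2) this gives
$$|\mathcal L_v|+|D_v\mathcal L_v|\le C\Lambda^2,\qquad|D_v\Lambda|\le C\Lambda .$$
Taking $F=X_v^{2l-1}/\Lambda$ in (A.3) now yields $\mathbb EX_v^{2l}\le Cl\,\mathbb EX_v^{2l-2}$. $\square$

### A.3 Concentration

**Proposition A.2.** Fix a regular family and $\epsilon,\eta>0$. There are $\eta',C>0$ with the following property. If $\langle k\rangle\le\eta'M$, there is a random variable $\Xi\ge0$ with $\mathbb Ee^{\Xi/C}\le C$ such that
$$\|\xi\|_\epsilon>\eta M\quad\Longrightarrow\quad M+\|\xi\|_\epsilon\le\Xi .$$

*Proof.* **Step 1: resampling.** For a block $\mathcal B$ let $V=\{u\in\mathcal B:\Pi(u)\ge1/M\}$. Let $\Psi_i(u)$ be the value of $\Psi$ after moving the $i$-th particle to $u$, and put
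$$\mathcal R_{\mathcal B}=\frac1{\nu(V)}\sum_{u_i\in V}\int_V\frac{\Psi_i(u)}{\Psi}\,du,$$
with $\mathcal R_{\mathcal B}=0$ if $\nu(V)=0$. Exchanging the integration variables $u$ and $u_i$ preserves $\nu(V)$, so $\mathbb E\mathcal R_{\mathcal B}\le|V|$. Also $\nu(V)\le C\Lambda^2$ by (A.2).

Let $\mathcal R=\sum_{\mathcal B}\mathcal R_{\mathcal B}$, and let $v_l=(1-u^2)\Pi u^l$ on $S_0$ and $v_l=0$ elsewhere. By Lemma A.1 it suffices to find an integer $n$ such that $\langle k\rangle\le M/n$ and $\|\xi\|_\epsilon>\eta M$ imply
$$\Lambda\le n\Big(\sum_{l\le n}|X_{v_l}|+\log(1+\mathcal R)\Big).$$

**Step 2: passage to a limit.** Suppose there is no such $n$. We then have a sequence of data and configurations with $\|\xi\|_\epsilon>\eta M$ and
$$M\to\infty,\qquad k/M\to0,\qquad\mathcal L_{v_l}/\Lambda^2\to0\ \text{ for each }l,\qquad\log(1+\mathcal R)/\Lambda\to0 .$$
Pass to a subsequence along which the data converge, $M/\Lambda\to\lambda\ge0$, and $\xi/\Lambda\to\xi_\infty$ weakly in the dual of $C^2(S)$. From now on $d,\Pi,\varrho,K$ denote the limiting datum.

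The limit $\xi_\infty$ has mass zero on each block. It is nonzero, since $\|\xi\|_\epsilon\ge\Lambda/C$ while $|\xi(T_{j,l})|\le C(1+l)^4\Lambda$.

Let $S^\circ=\{\Pi>0\}$. On $S^\circ$ we have $\xi_\infty=\nu_\infty-\mu_\infty$, where $\nu_\infty\ge0$ is the vague limit of $\nu/\Lambda$ and $\mu_\infty=\lambda\varrho\,\Pi^{-1}\varpi$. The potential $U(u)=\xi_\infty(\mathsf L(u,\cdot))$ is defined on $S^\circ$, with values in $[-\infty,\infty)$.

**Step 3: a variational inequality.** Let $u_*\in\mathcal B\cap S^\circ$ lie in the support of $\nu_\infty$, and choose particles $u_i\to u_*$. If $U_i$ is the potential of $\xi-\delta_{u_i}$, then
$$\log(\Psi_i(u)/\Psi)=2\kappa\big(U_i(u)-U_i(u_i)\big)+O(1).$$
Let $\varphi$ be a smooth probability density with compact support in the interior of $\mathcal B\cap S^\circ$. By Jensen's inequality,
$$\int\varphi\log(\Psi_i/\Psi)\,du\le\log\big(\|\varphi\|_\infty\nu(V)\mathcal R\big)\le o(\Lambda).$$
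We have $\int\varphi U_i/\Lambda\to\int\varphi U$. We also have $\limsup U_i(u_i)/\Lambda\le U(u_*)$. To see this, cut the kernel off smoothly near $u_*$. The far part converges in $C^2$, and in the near part one truncates the logarithm from below in the sum over particles. Hence
$$U\ge U_{\mathcal B}:=\operatorname*{ess\,sup}_{\mathcal B}U\quad\text{on }\ \mathcal B\cap S^\circ\cap\operatorname{supp}\nu_\infty.\tag{A.5}$$

Suppose that $\xi_\infty$ is a signed measure carried by $S^\circ$, with negative part at most $C\varpi$. Then $U$ is bounded above, and (A.5) shows that $\xi_\infty$ has finite energy. On each block,
$$(U-U_{\mathcal B})\,\xi_\infty=(U-U_{\mathcal B})\,\nu_\infty+(U_{\mathcal B}-U)\,\mu_\infty\ge0 .$$
Integration gives $\mathsf L(\xi_\infty,\xi_\infty)\ge0$, which contradicts regularity. This settles the case $d>0$.

**Step 4: the case $d=0$.** For $z\notin S_0$ close to $S_0$, put
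$$G(z)=\xi_\infty\Big(\frac{\mathbf 1_{S_0}}{z-\cdot}+\partial_1K(z,\cdot)\Big),\qquad y_\infty(z)=\frac{\lambda\varrho(z)}{z^2\sqrt{z^2-1}}.$$
Divide (A.4) by $\Lambda^2$ and pass to the limit. For all $l\ge0$ we obtain
$$\oint z^{l+2}(1-z^2)(G^2+2y_\infty G)\,dz=0 .$$
So $z^2(1-z^2)(G^2+2y_\infty G)$ extends holomorphically across $S_0$. Since $\varrho=1+z^2r$, the function $z^4(G+y_\infty)^2$ is holomorphic near $0$ and equals $-\lambda^2+O(z^2)$. By Stieltjes inversion, $-\pi^{-1}\operatorname{Im}(G+y_\infty)(u+i0)$ is the density of $\nu_\infty$ for small $u\ne0$. It is therefore nonnegative.

If $\lambda>0$, this sign forces $z^2(G+y_\infty)=-i\lambda+O(z^2)$ in the upper half-disc. The function $z^2y_\infty$ has the same expansion, so $G$ is bounded near $0$. Thus $\xi_\infty$ has a bounded density there, and Step 3 gives a contradiction.

If $\lambda=0$, then $(zG)^2$ is holomorphic near $0$ and real on the real axis. So $zG=b+O(|z|^{1/2})$ in the upper half-disc, with $b^2$ real. If $b$ were not real, the density of $\nu_\infty$ would change sign at $0$. Hence $b$ is real, $\nu_\infty$ is finite, and $\xi_\infty=b\delta_0+\nu_\infty$.

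Since $\xi_\infty$ is nonzero and neutral on each block, we have $b<0$, and $\nu_\infty\ne0$ on the block containing $S_0$. But then $zG$ is holomorphic near $0$, and $U(u)=b\log|u|+O(1)\to+\infty$ as $u\to0$. This contradicts (A.5). $\square$

## Appendix B. Proof of the expansion to all orders

We work in the fixed case. Given a bounded holomorphic $\varphi$ on $\mathcal O_\epsilon$, we solve
$$-\mathsf L(u,\sigma^\varphi)=\varphi(u)-t_j\quad(u\in S_j),\qquad\sigma^\varphi(S_j)=0\tag{B.1}$$
for a measure $\sigma^\varphi$ and constants $t_j$.

For $K=0$ the solution is $\mathcal N\varphi$, where $\mathcal NT_{j,l}=l\,T_{j,l}\varpi$. In general we put $\sigma^\varphi=\mathcal N\tilde\varphi$. The equation becomes $(1-K\mathcal N)\tilde\varphi=\varphi$, in the space of bounded holomorphic functions on $\mathcal O_\epsilon$ modulo locally constant ones. The operator $K\mathcal N$ is compact, and $1-K\mathcal N$ is injective by condition 3. So it is invertible, and its inverse is continuous in the datum and uniformly bounded.

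Define $v=v_\varphi$ by $-(v\mu)'=M\sigma^\varphi$ and $v(\pm1)=0$. Since $\int_{-1}^uT_l\,d\varpi$ is $\sqrt{1-u^2}$ times a polynomial for $l\ge1$, we have $v=(1-u^2)\Pi\psi$. The function $\psi$ does not depend on $M$, and it is bounded by $C\sup|\varphi|$ on any smaller ellipse. Equation (A.4) becomes
$$\xi(\varphi)=\mathsf m(\varphi)+\frac{\mathcal Q_v-\mathcal L_v}{2M},\qquad\mathsf m(\varphi)=\sum_jt_jk_j+\frac{\mu(vf'-qv')}{2M}.\tag{B.2}$$
The functional $\mathsf m$ is affine in $k$, independent of $M$, and continuous in the datum, including at $d=0$.

**Proposition B.1.** Fix a regular family and $\epsilon>0$. There is $\eta'>0$ such that the following hold for $\langle k\rangle\le\eta'M$. First, $\mathbb E\|\xi\|_{3\epsilon}^n\le C_n\langle k\rangle^n$ for all $n$. Second, for bounded holomorphic $F$ on $\mathcal O_{4\epsilon}^n$ and every $l_0$,
$$\mathbb E\,\xi^{\otimes n}(F)=\sum_{l<l_0}M^{-l}\mathsf a_l(k)+O\big(M^{-l_0}\langle k\rangle^{n+l_0}\sup|F|\big).$$
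Here $\mathsf a_l$ is a polynomial of degree at most $n+l$, continuous in the datum and in $F$. The term $\mathsf a_0=:\mathbb E_0\,\xi^{\otimes n}(F)$ is the moment of the Gaussian field with mean $\mathsf m(\varphi)$ and covariance $\sigma^\varphi(\varphi_1)/2\kappa$.

*Proof.* Apply (B.2) to $\varphi=e^{-3\epsilon l}T_{j,l}$, which is bounded by $1$ on $\mathcal O_{3\epsilon}$. Expanding $\psi$ in Chebyshev polynomials gives $|\mathcal L_v|\le C\Lambda\,\Xi'$ for all these $\varphi$ at once, where
$$\Xi'=\sum_{j,l}e^{-2\epsilon l}\big|X_{(1-u^2)\Pi T_{j,l}}\big| .$$
All moments of $\Xi'$ are bounded, by Lemma A.1. Also $|\mathcal Q_v|\le C(\|\xi\|_{2\epsilon}^2+\|\xi\|_{2\epsilon})$. On the event $\|\xi\|_\epsilon\le\eta M$, (A.1) then gives
$$\|\xi\|_{3\epsilon}\le C(\langle k\rangle+\Xi')+C\eta\|\xi\|_{3\epsilon}.$$
For small $\eta$ the last term is absorbed. Outside this event, Proposition A.2 gives $\|\xi\|_{3\epsilon}\le\Xi$. This proves the moment bound.

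Next let $F=\prod_a\xi(\varphi_a)$, and let $F_a$ be this product without its $a$-th factor. From (B.2) and (A.3),
$$\mathbb E[\xi(\varphi)F]=\mathsf m(\varphi)\,\mathbb EF+\frac1{2\kappa}\sum_a\sigma^\varphi(\varphi_a)\,\mathbb EF_a+\frac1{2M}\,\mathbb E\Big[\mathcal Q_vF+\frac1\kappa\sum_a\xi(v\varphi_a')F_a\Big].\tag{B.3}$$
By Chebyshev expansion this extends to holomorphic kernels, with an arbitrarily small loss of domain. The first two terms lower the degree in $\xi$ and form Wick's recursion. The last term carries a factor $1/M$ and raises the degree by at most one. We conclude by induction on $l_0$ and then on $n$. The case $l_0=0$ is the moment bound, and the finitely many losses of domain are chosen with total less than $\epsilon$. $\square$

## Appendix C. Computation of the free energy

In this appendix $I=I_0\cup\dots\cup I_{m-1}$ is a union of disjoint compact intervals of $\mathbb R$, in any order. The objects $R,\Delta,A,B$ are defined as in Section 3. Let
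$$\mu=\rho\,dx,\qquad\rho=\frac h{\pi\sqrt{|R|}},$$
with $h$ positive and analytic on $I$. With $N_j$ particles in $I_j$ and $k_j=N_j-\mu(I_j)$, put
$$Z(\mu)=\frac1{\prod_jN_j!}\int\exp\Big(\kappa\iint^{\ne}\log|x-x'|\,d\xi\,d\xi\Big)\prod_idx_i .$$
Choose increasing analytic charts $\gamma:S_j\to I_j$. In these charts the gas is that of Appendix A, with
$$\mathsf L(u,u')=\log|\gamma(u)-\gamma(u')|,\qquad f=-q\log\gamma' .$$
Condition 3 holds, in both the fixed and the free case, because a nonzero neutral measure has positive logarithmic energy [ST, Lemma I.1.8].

Define
$$\mathcal F(\mu)=(\kappa-1)\mu(\log\rho)+\kappa\mathcal D+\frac{3w-1}8\sum_e\log h(e)-\frac w4\log\Delta-\frac12\log|\det A|,\tag{C.1}$$
$$\mathcal D=\max\Big\{\iint\log|x-x'|\,d\zeta\,d\zeta+q\,\zeta(\log h)\ :\ \zeta(I_j)=k_j-\tfrac q2\Big\}.$$
The maximum is over signed measures of finite energy. The maximizer $\zeta$ exists by (B.1). It is characterized by the condition that $2\int\log|x-x'|\,d\zeta(x')+q\log h(x)$ is constant on each band.

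**Lemma C.1.** Let $I$ and $\mu$ be transported by the flow of an analytic vector field $v$, possibly time dependent, with the $N_j$ fixed. Then
$$\frac d{dt}(\log Z-\mathcal F)=\kappa\,(\mathbb E-\mathbb E_0)\,\mathcal T_v,\qquad\mathcal T_v=\iint\frac{v(x)-v(x')}{x-x'}\,d\xi\,d\xi-q\,\xi(v').$$

*Proof.* Transporting the particles too gives $\frac d{dt}\log Z=\kappa\,\mathbb E\mathcal T_v-(\kappa-1)\mu(v')$. Also $\frac d{dt}\mu(\log\rho)=-\mu(v')$. It remains to compute $\mathbb E_0\mathcal T_v$.

*The mean.* Integration by parts in (B.2) gives $\mathsf m(\varphi)=\sum_jt_jk_j+\frac q2\sigma^\varphi(\log\rho)$. The measure
$$\bar\xi=\zeta+\frac q4\sum_e\delta_e\tag{C.2}$$
has mass $k_j$ on $I_j$. Its potential is $-\frac q2\log\rho$ up to a constant on each band. So (B.1) shows that $\mathsf m=\bar\xi$.

Along the flow,
$$\frac d{dt}\log h(x(t))=-v'(x)+\frac12\sum_e\frac{v(x)-v(e)}{x-e}.\tag{C.3}$$
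Since $\zeta$ is stationary, we may compute $\frac d{dt}\mathcal D$ by transporting $\zeta$. By (C.3), the result is the sum of all terms of $\mathcal T_v(\bar\xi)$ that involve $\zeta$. Adding the terms that involve only atoms, we get
$$\mathcal T_v(\bar\xi)=\frac d{dt}\Big(\mathcal D+\frac{q^2}8\log\Delta\Big)-\frac{3q^2}{16}\sum_ev'(e).\tag{C.4}$$

*The covariance.* Take $\varphi(x)=1/(z'-x)$. The Stieltjes transform of $\sigma^\varphi$ is $2\big(B(z,z')-(z-z')^{-2}\big)$. Indeed, both functions have zero periods and boundary values with sum $-2(x-z')^{-2}$. Their difference is then a holomorphic differential on the curve with zero periods around the bands, so it vanishes.

The covariance therefore contributes $\oint v(z)B_0(z)\frac{dz}{2\pi i}$ to $\kappa\,\mathbb E_0\mathcal T_v$. Here $B_0(z)=-B(z,z^\dagger)$ is a rational function whose poles are the endpoints.

We recall the classical computation of its polar parts (cf. [KK]). Choose a polynomial $C_e$ of degree at most $m-2$ such that $\big(\frac1{z-e}-C_e(z)\big)\frac{dz}{\sqrt R}$ has zero periods around the bands. This differential is proportional to $B(\cdot,e)$. In the coordinate $\upsilon=\sqrt{z-e}$ we deduce
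$$B=\big((\upsilon-\upsilon')^{-2}+b+\dots\big)d\upsilon\,d\upsilon',\qquad b=-C_e(e)-\tfrac12\partial_e\log\Delta .$$
Thus $B_0=\frac1{16(z-e)^2}+\frac b{4(z-e)}+O(1)$.

On periods of $F\,dz/\sqrt R$ with $\deg F\le m-2$, the operator $2\partial_e$ acts by $F\mapsto\frac{F(z)-F(e)}{z-e}+F(e)C_e(z)$. This map has trace $C_e(e)$, so $\partial_e\log|\det A|=C_e(e)/2$. The contribution of the covariance is therefore
$$\frac1{16}\sum_ev'(e)-\frac d{dt}\Big(\frac18\log\Delta+\frac12\log|\det A|\Big).\tag{C.5}$$

Finally, (C.3) gives $\sum_ev'(e)=2\frac d{dt}\big(\log\Delta-\sum_e\log h(e)\big)$. So $\kappa$ times (C.4), plus (C.5), is the derivative of the last four terms of (C.1). $\square$

**Lemma C.2.** Keep the background fixed on $S$ and replace the charts by $u\mapsto\gamma(tu)$. As $t\to0$, $\log Z-\mathcal F$ tends to the sum over $j$ of the one-band quantities $\log Z_j-\mathcal F_j$ on $S_j=[-1,1]$.

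*Proof.* Let $\ell_j$ be the value of $t\gamma'(0)$ on $S_j$, and let $d_{jl}$ be the distance between the limit points of the bands $j$ and $l$. Directly from the integral,
$$\log Z=\sum_j\Big[\log Z_j+\big(\kappa k_j^2-(\kappa-1)N_j\big)\log\ell_j\Big]+2\kappa\sum_{j<l}k_jk_l\log d_{jl}+o(1).$$
Put $V=\prod_{j<l}d_{jl}$. Then $\Delta\sim V^4\prod_j2\ell_j$ and $|\det A|\to1/V$. On band $j$, the function $h$ tends to its one-band version multiplied by $\prod_{l\ne j}d_{jl}$.

Write $z_j=k_j-q/2$. In $\mathcal F$, the coefficient of $\log\ell_j$ is
$$-(\kappa-1)\mu(I_j)+\kappa z_j^2-\tfrac w4=\kappa k_j^2-(\kappa-1)N_j .$$
The coefficient of $\log d_{jl}$ is
$$\kappa\big(2z_jz_l+qz_j+qz_l\big)+\tfrac{3w-1}2-w+\tfrac12=2\kappa k_jk_l .$$
The remaining terms tend to $\sum_j\mathcal F_j$. $\square$

Introduce the constants
$$\mathsf f_\kappa=\kappa\log(2\pi\kappa)+1-\kappa-\log\Gamma(1+\kappa),\qquad\mathsf c_\kappa=3\chi+\tfrac12\log\kappa+\tfrac{1-7w}{12}\log2 .$$

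**Lemma C.3.** Let $I=[-1,1]$ and $\mu=M\varpi$, with $n=M+k$ particles and $|k|\le M/2$. Then
$$\log Z-\mathcal F=\mathsf f_\kappa n+(\kappa-1)(1-\log\pi)k+\mathsf c_\kappa+\sum_{1\le l<l_0}M^{-l}\mathsf a_l(k)+O\big(M^{-l_0}\langle k\rangle^{l_0+2}\big),$$
with polynomials $\mathsf a_l$ of degree at most $l+2$.

*Proof.* Selberg's integral gives
$$2^{\kappa k^2}Z=\frac{2^{2\kappa n^2+(1-\kappa)n}}{n!\,\kappa^n\,\Gamma(1+\kappa)^n}\cdot\frac{H(n)^2H(n+1)H(n-1)}{H(2n-1)}\cdot\frac{\Gamma(n-q)}{\Gamma(2n-q)}.$$
By (2.2) and Stirling's formula, the logarithm of the right-hand side is
$$(\kappa-1)n\log\frac{2n}\pi+\mathsf f_\kappa n+\frac{w-1}4\log n+\mathsf c_\kappa-\frac w2\log2$$
plus an asymptotic series in positive powers of $1/n$. In (C.1) we have $h=M$ and $\zeta=(k-q/2)\varpi$, so
$$\mathcal F=(\kappa-1)\Big(M\log\frac{2M}\pi+k\log2M\Big)-\kappa k^2\log2+\frac{w-1}4\log M-\frac w2\log2 .$$
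Subtract, and expand in $k/M$. $\square$

## Appendix D. Proof of the main theorem

Throughout, $s$ is large and $L=N'/s$ exceeds a constant depending only on $J$. After a translation we may assume that $0\in J$ and $P(0)\ne0$.

### D.1 The background

Let $\mu=N'\omega_p=N'\omega_{\bar p}$. Its density is $\frac{N'}{2\pi}|\nabla(\mathsf g(\cdot,p)+\mathsf g(\cdot,\bar p))|$. By reflection, $\partial(\mathsf g(\cdot,p)+\mathsf g(\cdot,\bar p))\,dx$ extends to an odd differential on the curve, with simple poles above $p$ and $\bar p$. Hence
$$\rho(x)=\frac{s\,|P_L(x)|}{\pi\,(1+(x-x_0)^2/L^2)\sqrt{|R(x)|}}.\tag{D.1}$$
Here $P_L$ is a real polynomial of degree $m$, and the corresponding differential has zero integral over each gap. The continuation of $\rho$ has residue $N'/2\pi i$ at $p$, which gives $|P_L(p)|=|R(p)|^{1/2}$.

It follows that $P_L\to P$ as $L\to\infty$, and that $L\,\mathsf g(\cdot,p)\to\Phi$ uniformly on $J$. Poisson's formula in the lower half-plane gives $\mathsf g(\bar p,p)=\frac1\pi\int_J L\,\mathsf g(x,p)|x-p|^{-2}dx$. So, as $N\to\infty$ at fixed $s$,
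$$\mu(I_j)\to s\Omega_j\ \ (j\ge1),\qquad N'\sum_j\mathsf g(c_j,p)\to\alpha_1s,\qquad N'^2\mathsf g(p,\bar p)\to\alpha_2s^2.\tag{D.2}$$
At finite $N$ we use $c_j$ for the zeros of $P_L$.

Now apply the inversion $x\mapsto x^*=-1/x$, which makes all bands compact. The law (2.1) keeps its form, with pole $p^*$. Put $\delta=\operatorname{Im}p^*$, so that $N'\delta\to s$. For all $z\in\mathbb C$, and all $z'$ off the bands,
$$\int\log|z-x|\,d\omega_{z'}(x)=\tilde{\mathsf g}^*(z,z')-\mathsf g^*(z',\infty).\tag{D.3}$$
In particular the potential of $\mu$ on $I^*$ is $N'\log|x-p^*|$ plus a constant. The conditioned ensemble is therefore the gas of Appendix C, with $\sum_{j\ge0}k_j=q$.

As charts we take $x=x_0-\ell/u$ on $I_0$, where $\ell=(b_m-a_1)/2$, and affine maps on the other bands, all followed by the inversion. Set
$$d=\ell/\sqrt{\ell^2+L^2},\qquad M=N'd ,$$
so that $M\to\ell s$. Then $p$ and $\bar p$ correspond to the two roots of $\Pi$.

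By (D.1), $\mu=M\varrho\,\Pi^{-1}\varpi$, where $\varrho$ is holomorphic on a fixed neighbourhood of $S$ and converges to a function positive on $S$. At the roots of $\Pi$, the densities of $\mu$ and $M\Pi^{-1}\varpi$ have the same residues $\pm N'/2\pi i$. So $\varrho=1$ there, and $r=(\varrho-1)/\Pi$ is holomorphic and converges too. These data, together with their limit at $L=\infty$, form a regular family in both the fixed and the free case.

### D.2 Deformation to Selberg integrals

Fix $\mathbf N$ with $\langle k\rangle\le\eta s$, for a small $\eta$. We deform the gas in three steps. In each we integrate Lemma C.1 and expand $(\mathbb E-\mathbb E_0)\mathcal T_v$ by Proposition B.1.

**Step 1.** On each segment, move $r$ linearly to its $\varpi$-mean $\bar r_j$. We must check that $\varrho$ stays positive. This is clear for $j\ge1$.

On $S_0$, the measure $M\Pi^{-1}\varpi$ has mass $N'$, so $-M\bar r_0=\sum_{j\ge1}\mu(I_j)$. By the maximum principle, this sum is at most $N'$ times the harmonic measure of $(a_1,b_m)$ in the upper half-plane. That bound equals $\frac2\pi N'\arcsin d$. For small $d$ we get $-\frac34\le\bar r_0\le0$, and hence $1+\Pi\bar r_0\ge\frac14$.

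The deformation is generated by the vector field with $-(v\mu)'=M(\bar r-r)\varpi$. As in Appendix B, it is uniformly holomorphic.

**Step 2.** Shrink the bands as in Lemma C.2. Up to constants that do not affect the fixed case, the data are $K(tu,tu')$ and $f(tu)$. They form a regular family for $t\in[0,1]$. Moreover
$$\mathcal T_v=t^{-1}\sum_j(k_j^2-qk_j)+\xi^{\otimes2}\big(\partial_t[K(tu,tu')]\big)+\xi\big(\partial_t[f(tu)]\big).$$
The singular term is deterministic, so it cancels in $\mathbb E-\mathbb E_0$.

At $t=0$ the bands decouple. Lemma C.3 applies to the bands $j\ge1$.

**Step 3.** On band $0$ the background is now $(N'd/\Pi-\mathsf n)\varpi$, where $\mathsf n=\sum_{j\ge1}\mu(I_j)$. Increase $d$ from its initial value $d_0$ to $1$, keeping $N'$ and $\mathsf n$ fixed. The mass does not change. The data are $r=-\mathsf n/(N'd)\in[-\frac34,0]$ and $K=f=0$, which form a regular family.

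A primitive of $d/(\Pi\sqrt{1-u^2})$ is $\arctan\frac u{d\sqrt{1-u^2}}$. So the velocity per unit of $\log d$ is $u(1-u^2)/\varrho$, which is uniformly holomorphic.

Put $d=d_0\lambda$. The large parameter is then $M\lambda$, and the term of order $l\ge1$ contributes
$$M^{-l}\int_1^{1/d_0}\mathsf a_l(k;\,d_0\lambda,\,\bar r_0/\lambda)\,\frac{d\lambda}{\lambda^{l+1}}.$$
This integral converges as $d_0\to0$, by dominated convergence. The remainders are integrable in the same way. At $d=1$, Lemma C.3 applies.

Adding the three steps and using $(\kappa-1)\sum_jk_j=w$, we obtain
$$\log Z=\mathcal F+\mathsf f_\kappa N+w(1-\log\pi)+m\,\mathsf c_\kappa+\sum_{1\le l<l_0}s^{-l}F_{l,L}(k)+O\big(s^{-l_0}\langle k\rangle^{l_0+2}\big).\tag{D.4}$$
The remainder is uniform in $N$. The polynomials $F_{l,L}$ have degree at most $l+2$, and converge as $L\to\infty$ to polynomials $F_l$.

### D.3 The non-decaying terms

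Dyson's circular integral, divided by $N!$, is
$$Z_N^\circ=\frac{(2\pi)^N\,\Gamma(1+\kappa N)}{N!\,\Gamma(1+\kappa)^N},\qquad\log Z^\circ_N=(\kappa-1)N\log\frac N{2\pi}+\mathsf f_\kappa N+\frac12\log\kappa+o(1).$$
The integral of the inverted weight (2.1) over $\mathbb R^N$, divided by $N!$, is $(2\delta)^{-\kappa NN'}Z_N^\circ$.

Write $\mathsf g_\infty=\mathsf g^*(p^*,\infty)$. Formula (D.3) at $z=p^*$ and at $z=\bar p^*$ shows that $\tilde{\mathsf g}^*(p^*,p^*)=\mathsf g(p,\bar p)+\log2\delta$. Using (D.3) again,
$$\log E_N(s;\mathbf N)=\log Z-\kappa N'^2\mathsf g(p,\bar p)+(\kappa-1)N'(\log2\delta-2\mathsf g_\infty)-\log Z_N^\circ.\tag{D.5}$$

We now evaluate (C.1) in the inverted variable. There
$$h(x)=\mathsf M\,\frac{|P^*(x)|}{|x-p^*|^2},\qquad P^*=\prod_j(x-c_j^*),\qquad\mathsf M=N'\delta\,\frac{|R^*(p^*)|^{1/2}}{|P^*(p^*)|}.$$
Applying (D.3) to each factor of $\rho$ gives
$$\mu(\log\rho)=N'\Big[\log\frac{N'}{2\pi}-\log2\delta+2\mathsf g_\infty+\sum_j\mathsf g(c_j,p)-2\maths f g(p,\bar p)\Big].\tag{D.6}$$

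Let $\mathfrak d=\sum_j\delta_{c_j^*}-\delta_{p^*}-\delta_{\bar p^*}$, which has mass $m-2$. The maximizer in $\mathcal D$ is
$$\zeta=-\frac q2\sum_j\omega_{c_j}+q\,\omega_p+\sigma_{k-\bar k^L},\qquad\bar k^L_j=\frac q2\Big(1-\sum_l\omega_{c_l}(I_j)+2\omega_p(I_j)\Big)\to\bar k_j.\tag{D.7}$$
Indeed, this measure has the required masses, and by (D.3) the required potential. Substituting it and using (D.3) once more,
$$\kappa\mathcal D=-\frac w4\,\tilde{\mathsf g}^*(\mathfrak d,\mathfrak d)-\frac w2(m-2)\log\mathsf M-\kappa Q(k-\bar k^L),$$
$$\tilde{\mathsf g}^*(\mathfrak d,\mathfrak d)=\sum_{j,l}\tilde{\mathsf g}^*(c_j^*,c_l^*)-4\log|P^*(0)|+4\log2\delta+o(1).$$

Insert these expressions and (D.4) into (D.5). The terms $N'\log2\delta$, $N'\mathsf g_\infty$ and $\mathsf f_\kappa N$ cancel. The remaining divergent terms combine as
$$(\kappa-1)\Big(N'\log\frac{N'}{2\pi}-N\log\frac N{2\pi}\Big)+w(1-\log\pi)-w\log2\delta\ \longrightarrow\ -w\log s .$$

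To return to the variable $x$, put $\mathsf p=|P(0)|$ and $\mathsf r=|R(0)|$. In the limit $N\to\infty$,
$$|P^*(0)|=\frac1{\mathsf p},\qquad\mathsf M=\frac{s\,\mathsf p}{\sqrt{\mathsf r}},\qquad\prod_eh(e^*)=s^{2m}\,\mathsf r^{2-2m}\prod_e|P(e)|,$$
$$\Delta^*=\mathsf r^{1-2m}\Delta,\qquad|\det A^*|=\mathsf r^{(m-1)/2}|\det A|,\qquad\sum_{j,l}\tilde{\mathsf g}^*(c_j^*,c_l^*)=\sum_{j,l}\tilde{\mathsf g}(c_j,c_l)-2m\log\mathsf p .$$
All powers of $\mathsf p$ and $\mathsf r$ cancel. The coefficient of $\log s$ is
$$-w-\tfrac w2(m-2)+\tfrac{3w-1}4\,m=\tfrac{m(w-1)}4,$$
and the numerical constant is $m\,\mathsf c_\kappa-\frac12\log\kappa$. Together with (D.2), this proves Theorem 4.1(i).

### D.4 Summation over the filling numbers

Apply Proposition A.2 in the free case, where the total mass of $\xi$ is $q$. We have $|\xi(S_j)|\le\|\xi\|_\epsilon$. So, given that $J$ is empty, the event $\max_j|N_j-\mu(I_j)|>\eta' M$ has probability at most $Ce^{-s/C}$, for any fixed $\eta'>0$ and uniformly in $N$. Letting $N\to\infty$,
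$$E(s)=\big(1+O(e^{-s/C})\big)\sum_{|\mathbf N-s\Omega|\le\eta s}E(s;\mathbf N).$$

For $l_0=1$ the remainder in part (i) is at most $C\eta\langle k\rangle^2$. If $\eta$ is small, the terms with $|k|>s^{1/4}$ therefore contribute $\mathcal A(s)\,O(e^{-\sqrt s/C})$.

For the other terms we expand the exponential of the series in (i). The coefficient of $s^{-l}$ is $e^{-\kappa Q(k-\bar k)}$ times a polynomial of degree at most $3l$. The remainder is this Gaussian times $O(\langle k\rangle^{3l_0}s^{-l_0})$. A polynomial multiple of a Gaussian is a linear combination of its derivatives, so summing over $\mathbf N$ gives Theorem 4.1(ii). $\square$

## Appendix E. Proof of the topological type expansion

Let $\hat W_n$ be the cumulants of $\xi\big(\frac1{z-\cdot}\big)$. By (A.2) and Proposition B.1 they are locally bounded on $D^n$, uniformly in $N$ and $\hbar$. By (D.1), the Stieltjes transform of $\mu$ tends to $s\,y(z)$. So along the subsequence,
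$$W_n=\hat W_n+\delta_{n,1}\,y/\hbar .$$

Apply (B.3) to $\varphi=1/(z_0-x)$ and let $N\to\infty$. By (C.2) and (D.7), the mean $\mathsf m(\varphi)$ tends to $W_1^{(1/2)}(z_0)$, because $\omega_p\to\delta_\infty$. By the proof of Lemma C.1, the covariance tends to $W_2^{(0)}$.

The density of $\sigma^\varphi$ is the jump of $2B(\cdot,z_0)$ across the bands, and the limiting density of $\mu$ is the jump of $s\,y$. So the definition of $v_\varphi$ gives $v_\varphi/2M\to\hbar\,\mathcal K(z_0,\cdot)$.

The term $\mathcal Q_v$ equals $\mathcal T_v$ in the inverted variable. Under a Möbius map $\gamma$, $\mathcal T_v$ changes by $(\xi(1)-q)\,\xi(v\gamma''/\gamma')$, which is zero. So it may be computed in the variable $x$. In the limit all test functions involved vanish at $\infty$, and Cauchy's formula on $\Gamma$ applies.

Dividing the generating series of (B.3) by that of the moments converts it to cumulants. We obtain the exact relation
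$$\begin{aligned}\hat W_{n+1}(z_0,Z)={}&\delta_{n,0}W_1^{(1/2)}+\delta_{n,1}W_2^{(0)}+\hbar\oint_\Gamma\frac{dz}{2\pi i}\,\mathcal K(z_0,z)\Big[\hat W_{n+2}(z,z,Z)\\&+\sum_{Z_1\sqcup Z_2=Z}\hat W_{1+|Z_1|}(z,Z_1)\hat W_{1+|Z_2|}(z,Z_2)+q\,\partial_z\hat W_{n+1}(z,Z)+\frac1\kappa\sum_a\frac{\hat W_n(z,Z\setminus z_a)}{(z-z_a)^2}\Big].\end{aligned}$$

Suppose that $\hat W_n=O(\hbar^{\min(n-2,l)})$ for all $n\ge2$, which is true for $l=0$. For $n\ge2$ the bracket is then $O(\hbar^{\min(n-2,l)})$, so the same statement holds with $l+1$. Hence $\hat W_n=O(\hbar^{n-2})$. Repeated substitution of the relation into itself gives an expansion to all orders, and its coefficients satisfy (3.1). This proves Theorem 4.2(i).

For (ii), let $\Psi$ be the weight (2.1), and put
$$Y(z)=\sum_i\frac1{z-\lambda_i}-\frac{N'}2\Big(\frac1{z-p}+\frac1{z-\bar p}\Big).$$
The last term tends to $0$ as $N\to\infty$. Comparing polar parts shows that
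$$\kappa(Y^2+qY')-\sum_i\Psi^{-1}\partial_{\lambda_i}\frac{\Psi}{z-\lambda_i}$$
vanishes at infinity and has only poles of order at most two, at $p$ and $\bar p$. Take the conditional expectation. The boundary terms of the sum give $\sum_e\partial_e\log E_N(s;\mathbf N)/(z-e)$. Hence
$$\big(1+(z-x_0)^2/L^2\big)^2\,R(z)\,\mathbb E[Y^2+qY']$$
is a polynomial of degree at most $2m+3$, and $\kappa\operatorname{Res}_{z=e}\mathbb E[Y^2+qY']=\partial_e\log E_N(s;\mathbf N)$. For polynomials of bounded degree, convergence and asymptotic expansions on an open set pass to the coefficients. This proves Theorem 4.2(ii). $\square$
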